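\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, enumerate}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tg}{\widetilde G}
\newcommand{\cq}{\mathcal{Q}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[The planar charged Bose gas]{The planar charged Bose gas has no condensate at zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bosons in the plane with logarithmic Coulomb repulsion are expected to have no Bose--Einstein condensate, even in the ground state. In 1994, Magro and Ceperley predicted that the one-body density matrix of the liquid decays with exponent $r_s/4$, where $r_s$ is the coupling strength. This paper proves the upper bound with exactly this exponent, at every density and uniformly in the volume. The $k$-body density matrix is bounded with exponent $k^2r_s/4$, and the condensate fraction is shown to vanish in all states that have asymptotically the ground state energy per particle. The main step is to show that fractional external charges are screened up to a bounded error in the energy.
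\end{abstract}

\maketitle
\tableofcontents

\section{Theory}
\subsection{The problem of condensation in the plane}\label{intro}
Place $N$ bosons on the torus $\Lambda=(\rr/L\zz)^2$, where $L^2=N$. Let $G$ be the mean-zero solution of $-\Delta G=2\pi(\delta_0-1/N)$. The charged Bose gas, also called bosonic jellium or the Bose Coulomb liquid, has the Hamiltonian
\[
H=-\frac12\sum_{i=1}^N\Delta_i+g\sum_{i<j}G(x_i-x_j),\qquad g>0.
\]
Any mass, charge and density can be reduced to this form by scaling, with small $g$ corresponding to high density. The plasma frequency is $\omega=\sqrt{2\pi g}$, and the customary coupling parameter is $r_s=\sqrt{2g/\pi}$. Put
\[
\eta:=\frac{\omega}{4\pi}=\frac{r_s}{4}.
\]
Let $E_0$ be the ground state energy and $\Psi$ the positive normalized ground state. It is unique, and hence translation invariant. Its one-body density matrix at separation $h$ is
\[
\gamma(h)=\int_{\Lambda^N}\Psi(x_1,x_2,\ldots,x_N)\Psi(x_1+h,x_2,\ldots,x_N)\,dx.
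\]
The gas has a Bose--Einstein condensate if the average of $\gamma$ over $\Lambda$ stays away from zero as $N\to\infty$ with $g$ fixed.

Magro and Ceperley \cite{mc} argued that there is no condensate for any $g$, and found by Monte Carlo simulation that $\gamma(h)$ decays like $|h|^{-\eta}$ in the liquid phase. The model has since served as an example of a superfluid without a condensate, and as a description of vortex lines in superconductors \cite{nb}. I have not found a mathematical proof of the absence of condensation for any value of $g$. The existing approaches are the following.
\begin{enumerate}
\item Hohenberg's argument \cite{hohenberg} excludes condensation in two dimensions at positive temperature. It gives nothing at zero temperature, where planar bosons with short-range forces can condense \cite{kls}.
\item The inequality of Pitaevskii and Stringari \cite{ps} bounds the occupation number of momentum $p$ from below by $n_0/(4S(p))-1/2$, where $n_0$ is the condensate fraction and $S$ is the structure factor. If $S$ obeys the plasmon law $S(p)\sim |p|^2/(2\omega)$, then $n_0=0$. This is the sum-rule argument of \cite{mc}. The plasmon law is standard in physics, but I know of no proof of it for this model. Even if it is granted, the inequality does not give a power law for $\gamma$.
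\item The exponent $\eta$ can be computed after replacing $H$ by a quadratic hydrodynamic Hamiltonian, as was done by Minguzzi, Davoudi and Tosi \cite{mdt}. The error in this approximation is not controlled.
\item For the classical planar Coulomb gas there is a rigorous theory of local bounds and fluctuations \cite{as,bbny,ls,thoma}. It relies on the explicit Gibbs density, and no such formula is available for $\Psi^2$.
\end{enumerate}

The main result of this paper, Theorem \ref{mainthm}, is that for every $g>0$,
\[
\gamma(h)\le C(g)(1+|h|)^{-r_s/4}\qquad\text{for all $N$ and $h$.}
\]
This settles the absence of condensation and proves the upper half of the predicted power law, with no logarithmic loss. I do not prove a matching lower bound. None is expected at low density, where the gas should form a Wigner crystal \cite{mc}.

The proof treats the question as one about fluctuations. The number $\gamma(h)$ is the Hellinger affinity between the conditional laws of $(x_2,\ldots,x_N)$ under $\Psi^2$, given $x_1=0$ and given $x_1=h$. Moving a particle from $0$ to $h$ changes the smoothed potential difference between these points by about $2\log|h|$. If the affinity were of order one, this potential difference would therefore fluctuate on the scale $\log|h|$. We will show that its fluctuations are at most of order $\sqrt{\log|h|}$, with the constant predicted by the plasmon law. The rest of this section develops the energy estimates needed for that.

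\subsection{Moving one particle}\label{movesec}
Write $|y|$ for the distance from $y$ to $0$ in $\Lambda$, $\jb y=(1+|y|^2)^{1/2}$, and $B(z,r)$ for a disc. Let $\nu(z,r)$ be the number of particles in $B(z,r)$. The letters $C$ and $c$ stand for positive constants. These, and the constants implicit in $O(1)$, may depend on $g$, on any subscripts, and on the integer $k$ introduced in Section~\ref{screensec}. They never depend on $N$, on locations in $\Lambda$, or on the backgrounds defined below. We assume that $L$ exceeds a large constant of this kind, since the theorems are trivial for bounded $L$. By scaling from the unit torus,
\begin{equation}\label{green}
G(y)=\log(L/|y|)+O(1),\qquad |\nabla^rG(y)|\le C_r|y|^{-r}\quad(r\ge1).
\end{equation}

Fix a radial probability density $\chi$ that is positive exactly on the open unit disc and has a smooth square root. Write $\chi_z=\chi(\cdot-z)$, $\theta=\chi*\chi$ and $\tg=G*\theta$. Then $\sqrt\theta\in H^1$, because $|\nabla\theta|^2/\theta\le(|\nabla\chi|^2/\chi)*\chi$. Also, $\tg$ satisfies \eqref{green} with $\jb y$ in place of $|y|$. Define
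\[
K(y):=\int\log|y-w|\,\theta(w)\,dw-\log|y|=\int\log_+\frac{|w|}{|y|}\,\theta(w)\,dw,
\]
where the second equality is Newton's theorem. Thus $K\ge0$, $K\ge c$ on $B(0,1)$, $K=0$ outside $B(0,2)$, and $|\nabla^rK(y)|\le C_r|y|^{-r}$ for $r\ge1$. Comparing Laplacians and means gives
\begin{equation}\label{split}
G=\tg+K-\frac1N\int K.
\end{equation}
For a function $\tau$ of mean zero, let
\[
D(\tau):=\iint G(y-z)\tau(y)\tau(z)\,dy\,dz=\frac1{2\pi}\int|\nabla G*\tau|^2.
\]
Orthogonal projection onto gradients gives Thomson's principle:
\begin{equation}\label{thomson}
D(\tau)\le2\pi\int|\xi|^2\qquad\text{whenever }\dv\xi=-\tau.
\end{equation}

We will need to vary the neutralizing charge.
\begin{defn}
A background is a smooth function $m:\Lambda\to[1/2,2]$ with $\int m=N$.
\end{defn}
Given a background $m$ and a configuration $x\in\Lambda^N$, put
\[
\rho:=\sum_i\chi_{x_i},\qquad V:=G*(\rho-m),\qquad W:=\chi*V,
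\]
\[
U_m(x):=\frac12D(\rho-m)+\sum_{i<j}K(x_i-x_j),\qquad H_m:=-\frac12\sum_i\Delta_i+gU_m.
\]
By \eqref{split},
\begin{equation}\label{expand}
U_m(x)=\sum_{i<j}G(x_i-x_j)-\sum_i(G*\chi*m)(x_i)+\text{const},
\end{equation}
where the constant does not depend on $x$. In particular, $H_1$ and $H$ differ by a constant.

Consider $H_m$ on all of $L^2(\Lambda^N)$, with form domain $H^1(\Lambda^N)$. Its lowest eigenvalue $E(m)$ is simple and has a positive normalized eigenfunction $\Psi_m$ \cite[Section XIII.12]{rs}. Hence $\Psi_m$ is symmetric, $\Psi_1=\Psi$, and trial functions need not be symmetric. Let $\ee_m$ be expectation under $\Psi_m^2$. Operator inequalities are meant in the sense of forms. Testing the eigenvalue equation against $f^2\Psi_m$ gives, for real Lipschitz $f$,
\begin{equation}\label{gsr}
\bigl(f\Psi_m,(H_m-E(m))f\Psi_m\bigr)=\tfrac12\ee_m|\nabla f|^2.
\end{equation}

The next lemma compares a ground state with the state obtained by removing a particle and inserting it elsewhere. The weight $f$ selects the configurations in which the move is made. Write $x^{i\to w}$ for $x$ with $x_i$ replaced by $w$.

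\begin{lmm}\label{movelmm}
Let $m,m'$ be backgrounds, let $f$ be a real Lipschitz function on $\Lambda^N$, and fix $i$. Let $a$ be either $x_i$ or a fixed point of $\Lambda$, and put
\[
\overline U(x):=\int U_{m'}(x^{i\to w})\theta(w-a)\,dw.
\]
Then
\begin{multline}\label{move}
\tfrac12\|\nabla_i(f\Psi_m)\|^2+\ee_m\bigl[f^2\bigl(E(m')-E(m)+gU_m-g\overline U\bigr)\bigr]\\
\le\tfrac12\ee_m|\nabla f|^2+C\ee_mf^2.
\end{multline}
If $m'=m$, then moreover
\begin{equation}\label{gain}
U_m-\overline U\ge W(x_i)-W(a)+\sum_{j\ne i}K(x_i-x_j)-\log\jb{x_i-a}-C.
\end{equation}
\end{lmm}
\begin{proof}
Let $\Phi=f\Psi_m$. For fixed $x_i$, use $\Phi(x)\sqrt{\theta(w-a)}$, as a function of $x^{i\to w}$, as a trial function for $H_{m'}$. Integrating the resulting inequality over $x_i$ gives
\[
E(m')\|\Phi\|^2\le\frac12\sum_{j\ne i}\|\nabla_j\Phi\|^2+\frac12\|\nabla\sqrt\theta\|^2\|\Phi\|^2+g\int\overline U\Phi^2.
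\]
Together with \eqref{gsr}, this proves \eqref{move}.

Now let $m'=m$. By \eqref{split}, the terms of \eqref{expand} that involve $x_i$ add up to
\[
W(x_i)-\tg(0)+\sum_{j\ne i}K(x_i-x_j)+O(1).
\]
In $\overline U$ they are replaced by
\[
\sum_{j\ne i}\tg(a-x_j)-(\tg*\chi*m)(a)=W(a)-\tg(a-x_i)+O(1),
\]
where we used that $(G-\tg)*\chi*m$ is bounded. Since $\tg(0)-\tg(y)=\log\jb y+O(1)$, this gives \eqref{gain}.
\end{proof}

\subsection{A first use: counting particles}
Taking $a=x_i$ spreads a particle out around its old position. This lowers the energy if the particle sits in a crowd, whatever the distant particles do.

\begin{lmm}\label{countlmm}
For every background $m$, every $z\in\Lambda$ and every $p\ge1$,
\[
\ee_m\nu(z,1)^p\le C_p,\qquad \sum_i\int1_{\{x_i\in B(z,1)\}}|\nabla_i\Psi_m|^2\le C.
\]
\end{lmm}
\begin{proof}
With $m'=m$ and $a=x_i$, Lemma \ref{movelmm} reads
\begin{equation}\label{stay}
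\|\nabla_i(f\Psi_m)\|^2+\ee_m\Bigl[f^2\sum_{j\ne i}K(x_i-x_j)\Bigr]\le C\ee_m\bigl[|\nabla f|^2+f^2\bigr].
\end{equation}
Let $0\le\zeta\le1$ be a smooth cutoff, equal to $1$ on $B(z,1/4)$ and supported in $B(z,1/2)$. Let $X=\sum_j\zeta(x_j)^2$, so that $|\nabla X|^2\le CX$. If $\zeta(x_i)\ne0$, then $\sum_{j\ne i}K(x_i-x_j)\ge c(X-1)$. Take $f=\zeta(x_i)(1+X)^p$ in \eqref{stay} and sum over $i$. This gives
\[
\ee_m(1+\nu(z,1/4))^{2p+2}\le\ee_m(1+X)^{2p+2}\le C_p\ee_m(1+\nu(z,1/2))^{2p+1}.
\]
Let $M$ be the supremum over $z$ of the $L^{2p+2}$ norm of $1+\nu(z,1/2)$. It is at most $N+1$. Covering a disc of radius $1/2$ by discs of radius $1/4$, we get $M^{2p+2}\le C_pM^{2p+1}$, and so $M\le C_p$. Another covering proves the first claim. For the second, take $f=\zeta(x_i)$ in \eqref{stay}, sum over $i$, and use the first.
\end{proof}

\subsection{Bounding the electric field}
The field is harder to control than the particle number, because it can be produced by charges far away. Let
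\[
Y_r(z):=1+\nu(z,r)+\sup_{B(z,r)}|\nabla V|.
\]
We will show that a strong field at $z$ forces some particle to sit at a much higher potential than that of $z$. Moving this particle to $z$ would lower the energy.

\begin{thm}\label{fieldthm}
For every background $m$, every $z\in\Lambda$ and every $r\ge1$, we have $\ee_mY_r(z)^2\le C_r$.
\end{thm}
\begin{proof}
Define
\[
\nu_*(z):=1+\sum_j\jb{x_j-z}^{-5/2},\qquad R(z):=\nu_*(z)+\sup_{B(z,1)}|\nabla W|.
\]
By Lemma \ref{countlmm} and Minkowski's inequality, every moment of $\nu_*(z)$ is bounded. The values of $\nu_*$ at points a bounded distance apart are comparable. The gradient of $G-G*\chi$ is integrable and supported in the unit disc, so $|\nabla V|\le|\nabla W|+C\nu_*$. It therefore suffices to bound
\[
M:=\sup_z\bigl(\ee_mR(z)^{15}\bigr)^{1/15}.
\]
Note that $1\le M<\infty$ for each $N$. We will prove that $\ee_mR(0)^{15}\le CM^{14}$. The same argument applies at every centre, and so gives $M\le C$. Put
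\[
b_i:=\jb{x_i},\qquad P_i:=\bigl(W(x_i)-W(0)-b_i/2\bigr)_+.
\]

The first step is deterministic. If $u\ge0$ is smooth on $\rr^2$, then
\begin{equation}\label{harnack}
\sup_{B(y,2)}(u+|\nabla u|)\le C\Bigl(u(y)+\sup_{B(y,4)}|\Delta u|\Bigr).
\end{equation}
To see this, subtract the logarithmic potential of $1_{B(y,4)}\Delta u$, whose $C^1$ norm on $B(y,4)$ is at most $C\sup_{B(y,4)}|\Delta u|$, and apply Harnack's inequality and the gradient estimate to the harmonic remainder plus a constant.

Lift $W$ periodically to $\rr^2$, and let
\[
S(y):=W(y)-W(0)-(1+|y|^2)^{1/2},
\]
with the Euclidean norm. Let $Z$ be the maximum of $S$, attained at $y^*$. We apply \eqref{harnack} to $u=Z-S$, which satisfies $|\Delta u|\le C\nu_*$. At $y=0$ it gives
\[
R(0)\le C(\nu_*(0)+Z_+).
\]
At $y^*$ we have $\Delta S\le0$, so
\[
2\pi(\chi*m-\chi*\rho)(y^*)=\Delta W(y^*)\le2.
\]
As $m\ge1/2$, this forces $(\chi*\rho)(y^*)>0$. Hence a lift $\tilde x_i$ of some particle lies in $B(y^*,2)$. By \eqref{harnack} at $y^*$, we have $S(\tilde x_i)\ge Z-C\nu_*(x_i)$. The Euclidean norm of $\tilde x_i$ is at least $|x_i|$, and so
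\[
Z\le P_i+C\nu_*(x_i)-b_i/2.
\]
Since $(s-t)_+^{15}\le s^{18}t^{-3}$ for $s,t>0$, we conclude that
\begin{equation}\label{select}
R(0)^{15}\le C\nu_*(0)^{15}+C\sum_iP_i^{15}+C\sum_ib_i^{-3}\nu_*(x_i)^{18}.
\end{equation}

The second step is to bound $P_i$. As a function of the configuration,
\[
\nabla_j\bigl(W(x_i)-W(0)\bigr)=\nabla\tg(x_j-x_i)-\nabla\tg(x_j)+1_{\{j=i\}}\nabla W(x_i).
\]
For all $w,y\in\Lambda$,
\[
|\nabla\tg(w-y)-\nabla\tg(w)|^2\le C\jb y^{1/2}\bigl(\jb w^{-5/2}+\jb{w-y}^{-5/2}\bigr).
\]
Indeed, if $|w|\le2|y|$, bound the two gradients separately. Otherwise the left side is at most $C|y|^2\jb w^{-4}$. Therefore
\[
|\nabla P_i|^2\le Cb_i^{1/2}Q_i^2,\qquad Q_i:=\nu_*(0)+\nu_*(x_i)+|\nabla W(x_i)|\ge1.
\]
Lemma \ref{movelmm} with $m'=m$, $a=0$ and $f=P_i^7$ now gives
\[
\ee_m\bigl[P_i^{14}(P_i+b_i/2-\log b_i-C)\bigr]\le C\ee_m\bigl[P_i^{12}b_i^{1/2}Q_i^2\bigr].
\]
For numbers $P\ge0$ and $b,Q\ge1$, we have
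\begin{align*}
CP^{12}b^{1/2}Q^2-\tfrac14bP^{14}&\le C'b^{-5/2}Q^{14},\\
(C+\log b-\tfrac14b)P^{14}-\tfrac12P^{15}&\le C'b^{-5/2}.
\end{align*}
The first left side is positive only if $P^2\le4CQ^2b^{-1/2}$, and the second only if both $b$ and $P$ are bounded. Consequently,
\begin{equation}\label{pbound}
\ee_mP_i^{15}\le C\ee_m\bigl[b_i^{-5/2}Q_i^{14}\bigr].
\end{equation}

It remains to sum over the particles. For any function $Q\ge0$ on $\Lambda$,
\[
\sum_ib_i^{-5/2}Q(x_i)\le C\int\jb z^{-5/2}\nu_*(z)\sup_{B(z,1)}Q\,dz.
\]
So the last sum in \eqref{select} has bounded expectation. By \eqref{pbound} and H\"older's inequality,
\[
\sum_i\ee_mP_i^{15}\le C\int\jb z^{-5/2}\,\ee_m\bigl[\nu_*(z)(R(0)+R(z))^{14}\bigr]\,dz\le CM^{14}.
\]
Thus \eqref{select} gives $\ee_mR(0)^{15}\le CM^{14}$, as required.
\end{proof}

Two consequences are immediate. The theorem and \eqref{stay} with $f=1$ bound all three parts of the energy, so that
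\begin{equation}\label{extensive}
E(m)\le CN.
\end{equation}
Also, $\int u(\rho-m)=(2\pi)^{-1}\int\nabla u\cdot\nabla V$ for smooth $u$, and hence
\begin{equation}\label{mean}
\Bigl|\ee_m\int u(\rho-m)\Bigr|\le C\int|\nabla u|.
\end{equation}
Because \eqref{mean} holds for every background, it can be turned into an operator inequality.

\begin{cor}\label{lincor}
Let $m$ be a background with values in $[3/4,5/4]$, and let $u$ be smooth with $|\Delta u|\le1$. Then
\[
H_m-E(m)\ge g\int u(\rho-m)-C\int\bigl(|\nabla u|+|\nabla u|^2\bigr).
\]
\end{cor}
\begin{proof}
Let $\tau=-\Delta u/(2\pi)$. Then $m+\tau$ is a background, $D(\tau)=(2\pi)^{-1}\int|\nabla u|^2$, and
\begin{equation}\label{shift}
U_m-U_{m+\tau}=\int u(\rho-m)-\tfrac12D(\tau)=\int u(\rho-m-\tau)+\tfrac12D(\tau).
\end{equation}
Use $\Psi_{m+\tau}$ as a trial function for $H_m$. The last expression in \eqref{shift}, together with \eqref{mean} for $m+\tau$, gives
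\[
E(m)\le E(m+\tau)+C\int|\nabla u|+\frac g2D(\tau).
\]
The claim follows from this, the inequality $H_{m+\tau}\ge E(m+\tau)$, and the first equality in \eqref{shift}.
\end{proof}

\subsection{Screening of whole and fractional charges}\label{screensec}
Fix an integer $k\ge1$, and let $\ell=C_0k$, where $C_0\ge4$ is a large absolute constant. Define
\[
\alpha_y:=\ell^{-2}\chi\bigl((\cdot-y)/\ell\bigr).
\]
We take $C_0$ large enough that $k\alpha_y\le1/4$. One more condition on $C_0$ will appear in the proof of Theorem \ref{gaussthm}.

Suppose that some background charge is carried from one place to another. The electrostatic energy of the resulting dipole grows like the logarithm of the distance. We want to bound the change in the ground state energy independently of the distance. For a whole unit of charge, this can be done by carrying a particle along.

\begin{lmm}\label{unitlmm}
If $m$ and $m'=m-\alpha_y+\alpha_z$ are backgrounds, then $E(m')\le E(m)+C$.
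\end{lmm}
\begin{proof}
Apply \eqref{mean} to a cutoff that equals $1$ on $B(y,r)$ and vanishes outside $B(y,r+1)$. This gives $\ee_m\nu(y,r+2)\ge\pi r^2/2-Cr$. Fix a constant $r$ for which the right side is at least $1$. Let $\zeta$ be a cutoff that equals $1$ on $B(y,r+2)$ and vanishes outside $B(y,r+3)$. Then $\ee_m\sum_i\zeta(x_i)^2\ge1$.

Suppose that $\zeta(x_i)\ne0$ and $|w-z|\le2$. Replacing $(x,m)$ by $(x^{i\to w},m')$ adds $\tau_1+\tau_2$ to $\rho-m$, where
\[
\tau_1=\alpha_y-\chi_{x_i},\qquad\tau_2=\chi_w-\alpha_z.
\]
These functions are bounded, have mean zero, and are supported within a bounded distance of $y$ and $z$ respectively. So $D(\tau_1)+D(\tau_2)\le C$ by \eqref{green}. For a large enough constant $r'$,
\begin{align*}
U_{m'}(x^{i\to w})-U_m(x)&\le\int V(\tau_1+\tau_2)+D(\tau_1)+D(\tau_2)+\sum_{j\ne i}K(w-x_j)\\
&\le CY_{r'}(y)+CY_{r'}(z)+\sum_{j\ne i}K(w-x_j).
\end{align*}
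The average of the last sum against $\theta(w-z)\,dw$ is at most $C\nu(z,4)$. Apply \eqref{move} with $a=z$ and $f=\zeta(x_i)$, and sum over $i$. We get
\[
(E(m')-E(m))\,\ee_m\sum_i\zeta(x_i)^2\le C\ee_m\bigl[Y_{r'}(y)(Y_{r'}(y)+Y_{r'}(z))\bigr].
\]
The right side is bounded by Theorem \ref{fieldthm}.
\end{proof}

A fraction of a particle cannot be carried along. Instead we will deform the whole gas by a slowly varying flow. The first-order change in the energy could a priori be logarithmically large, but the second-order change is bounded. By running the flow in both directions until the charge becomes an integer, we cancel the first-order term. It will be useful to treat several dipoles at once.

\begin{defn}\label{dipdef}
A system of $J$ dipoles with constant $A$ is a function
\[
\sigma=\sum_{j=1}^J(\alpha_{y_j}-\alpha_{z_j})
\]
whose $2J$ centres are at mutual distance at least $2\ell$, and for which there is a smooth vector field $\xi$ with
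\[
\dv\xi=-\sigma,\qquad|\nabla^r\xi|\le A\kappa^{1+r}\quad(0\le r\le4).
\]
Here $\kappa(y)$ is the maximum of $\jb{y-p}^{-1}$ over the centres $p$.
\end{defn}

\begin{thm}\label{screenthm}
If $\sigma$ is a system of $J$ dipoles with constant $A$, then
\[
E(1+q\sigma)\ge E(1)-C_AJq\qquad\text{for }0\le q\le k.
\]
\end{thm}
\begin{proof}
In this proof constants may depend on $A$. For $s\in[0,k]$, the function $m_s=1+s\sigma$ is a background with values in $[3/4,5/4]$. Fix $q$. We will construct a function $\cq$ on $[0,k]$ such that
\begin{equation}\label{touch}
\cq(s)\ge E(m_s),\qquad\cq(q)=E(m_q),\qquad|\cq''(s)|\le CJ.
\end{equation}
This suffices. Indeed, $kJ$ applications of Lemma \ref{unitlmm} give $E(m_k)\ge E(1)-CkJ$, and then
\[
E(m_q)\ge\Bigl(1-\frac qk\Bigr)\cq(0)+\frac qk\cq(k)-CJq(k-q)\ge E(1)-CJq.
\]

Let $v_s=\xi/m_s$, so that $\partial_sm_s+\dv(m_sv_s)=0$. Let $T_s$ be the flow of $v_s$ with $T_q$ equal to the identity. Write $\nabla T_s$ for its Jacobian matrix and $d_s$ for the determinant. The continuity equation gives
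\begin{equation}\label{push}
d_s\cdot(m_s\circ T_s)=m_q.
\end{equation}
We have $\partial_sT_s=v_s\circ T_s$ and $\partial_s^2T_s=w_s\circ T_s$, where
\[
w_s=-\sigma\xi/m_s^2+(v_s\cdot\nabla)v_s.
\]
Since $\sigma=-\dv\xi$, the hypothesis on $\xi$ implies
\[
|\nabla^rv_s|\le C\kappa^{1+r}\quad(r\le3),\qquad|\nabla^rw_s|\le C\kappa^{3+r}\quad(r\le2).
\]
By Gronwall's inequality, $T_s(y)-y$, $\nabla T_s$, $(\nabla T_s)^{-1}$ and $\nabla^2T_s$ are bounded. In particular, the maps $T_s$ are uniformly bi-Lipschitz. Note also that $\kappa$ has comparable values at points a bounded distance apart, and that
\begin{equation}\label{kappa}
\int\kappa^4\le CJ.
\end{equation}

Call a function of $s$ \emph{slow at $y$} if it is bounded by $C$, its first derivative by $C\kappa(y)^2$, and its second derivative by $C\kappa(y)^4$. This property is preserved by products, by averages, and by composition with functions having bounded derivatives up to order two on the relevant range. Differentiating the formulas for $\partial_sT_s$ and $\partial_s^2T_s$ in space shows that $\nabla T_s(y)$ and $\nabla^2T_s(y)$ are slow at $y$. So are $(\nabla T_s(y))^{-1}$, $d_s(y)^{\pm1}$ and $\nabla\log d_s(y)$. If $|y-y'|$ is bounded, then
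\begin{equation}\label{quot}
\frac{T_s(y)-T_s(y')}{|y-y'|}
\end{equation}
is slow at $y$, as one sees by integrating $\nabla T_s$ along the segment. Its length is at least $c$.

Define a normalized trial function $\Phi_s$ for $H_{m_s}$ by
\[
\Phi_s(T_sx_1,\ldots,T_sx_N):=\Psi_{m_q}(x)\prod_id_s(x_i)^{-1/2}.
\]
We examine the three parts of its energy, always in the variables $x$.

The kinetic energy is
\[
\cq_1(s)=\frac12\sum_i\int\Bigl|\nabla T_s(x_i)^{-\top}\Bigl(\nabla_i\Psi_{m_q}-\frac12\Psi_{m_q}\nabla\log d_s(x_i)\Bigr)\Bigr|^2dx.
\]
The integrand is a quadratic form in $(\nabla_i\Psi_{m_q},\Psi_{m_q})$ whose coefficients are slow at $x_i$. By Lemma \ref{countlmm} and \eqref{kappa},
\[
|\cq_1''|\le C\sum_i\int\kappa(x_i)^4\bigl(|\nabla_i\Psi_{m_q}|^2+\Psi_{m_q}^2\bigr)\le CJ.
\]

The short-range energy is
\[
\cq_2(s)=g\,\ee_{m_q}\sum_{i<j}K(T_sx_i-T_sx_j).
\]
Only pairs at a bounded distance contribute. For such a pair, the bounds $|\nabla^rK(y)|\le C|y|^{-r}$ for $r=1,2$ and the properties of \eqref{quot} show that the second derivative of the summand is at most $C\kappa(x_i)^4$ in absolute value. So $|\cq_2''|\le CJ$, again by Lemma \ref{countlmm} and \eqref{kappa}.

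The remaining part is $\frac g2\ee_{m_q}D(\rho_s-m_s)$, where $\rho_s=\sum_i\chi_{T_sx_i}$. We bound it using \eqref{thomson}. Let
\[
\beta_{i,s}(y):=d_s(y)\chi(T_sy-T_sx_i).
\]
This is a probability density supported in $B(x_i,r_0)$ for a constant $r_0$. It is slow at $x_i$, uniformly in $y$, and $\beta_{i,q}=\chi_{x_i}$. Given a mean-zero $\tau\in L^2(B(x_i,r_0))$, solve $-\Delta u=\tau$ in this disc with Neumann boundary conditions, and let $\mathcal N_i\tau$ be $\nabla u$ extended by zero. The map $\mathcal N_i$ is linear, $\|\mathcal N_i\tau\|_2\le C\|\tau\|_2$, and $\dv\mathcal N_i\tau=-\tau$ as distributions on $\Lambda$. With $V=G*(\rho-m_q)$, put
\[
\Theta_s:=\frac{\nabla V}{2\pi}+\sum_i\mathcal N_i(\beta_{i,s}-\beta_{i,q}).
\]
By \eqref{push},
\[
-\dv\Theta_s=\sum_i\beta_{i,s}-m_q=d_s\cdot\bigl((\rho_s-m_s)\circ T_s\bigr).
\]
Define $\Xi_s$ by $\Xi_s\circ T_s=d_s^{-1}(\nabla T_s)\Theta_s$. For smooth $u$, a change of variables gives
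\[
\int\Xi_s\cdot\nabla u=\int\Theta_s\cdot\nabla(u\circ T_s)=\int u(\rho_s-m_s).
\]
So $\dv\Xi_s=-(\rho_s-m_s)$, and \eqref{thomson} yields
\[
\frac g2\ee_{m_q}D(\rho_s-m_s)\le\cq_3(s):=\pi g\,\ee_{m_q}\int d_s^{-1}|(\nabla T_s)\Theta_s|^2,
\]
with equality at $s=q$. For $r=0,1,2$ and every $z$,
\[
\|\partial_s^r\Theta_s\|_{L^2(B(z,1))}\le C\kappa(z)^{2r}Y_{r_0+1}(z).
\]
The coefficients of the quadratic form in $\cq_3$ are slow. Hence Theorem \ref{fieldthm} and \eqref{kappa} give
\[
|\cq_3''|\le C\int\kappa(z)^4\,\ee_{m_q}Y_{r_0+1}(z)^2\,dz\le CJ.
\]
These bounds, and the analogous ones for first derivatives, also justify differentiation under the integrals. The function $\cq=\cq_1+\cq_2+\cq_3$ satisfies \eqref{touch}.
\end{proof}

\subsection{Relation to earlier methods}
Moving one charge to a better position is a familiar device for classical Coulomb systems. It goes back to an unpublished separation argument of Lieb, discussed in \cite{thoma}. Lemma \ref{countlmm} is a quantum counterpart of Thoma's isotropic averaging \cite{thoma}, and Theorem \ref{fieldthm} plays the role of the classical local laws \cite{as}. Absorbing a linear statistic into the background, and comparing backgrounds by transport, are techniques from the classical fluctuation theory \cite{bbny,ls}. Deforming in two opposite directions to cancel a first-order term is the mechanism of Pfister's proof of the Mermin--Wagner theorem \cite{pfister}. The additional point in Theorem \ref{screenthm} is that the two deformations are stopped at integer charges, where Lemma \ref{unitlmm} applies.

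The next section also uses the principle that a perturbation with large Hellinger affinity forces large fluctuations of any statistic that it displaces; see Chatterjee \cite[Lemmas 1.2 and 1.3]{chatterjee}. We use it in the contrapositive, with exponential weights as in the work of McBryan and Spencer \cite{ms}. The exponential tilting of a ground state is in the spirit of Agmon's estimates~\cite{agmon}.

\section{Applications}
\subsection{Fluctuations of the potential}
Write $\ee=\ee_1$ for expectation in the ground state of $H$. For smooth $u$, let
\[
F(u):=\int u(\rho-1)=\sum_i(\chi*u)(x_i)-\int u.
\]
For $|h|\ge4\ell$, let $\sigma_h=\alpha_0-\alpha_h$ and $\psi_h=G*\sigma_h$. Then $F(\psi_h)$ is the smoothed potential difference between $0$ and $h$. By \eqref{green},
\begin{equation}\label{psider}
|\nabla^r\psi_h(y)|\le C_r\bigl((\ell+|y|)^{-r}+(\ell+|y-h|)^{-r}\bigr)\qquad(r\ge1),
\end{equation}
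where $C_r$ depends only on $r$. Thus $\pm\sigma_h$ is a system of one dipole, with $\xi=\pm\nabla\psi_h/(2\pi)$ and an absolute constant $A$. Also by \eqref{green},
\begin{equation}\label{psival}
\psi_h=\begin{cases}\log|h|+O(1)&\text{on }B(0,\ell),\\-\log|h|+O(1)&\text{on }B(h,\ell),\end{cases}
\qquad D(\sigma_h)=2\log|h|+O(1).
\end{equation}
The plasmon law predicts that $F(\psi_h)$ has variance close to $(2\omega)^{-1}\int|\nabla\psi_h|^2$, which is $(2\pi/\omega)\log|h|+O(1)$. The following theorem gives a Gaussian upper bound with this variance. The optional term $u$ will be used to count the particles near $0$ and $h$.

\begin{thm}\label{gaussthm}
Let $|h|\ge4\ell$ and $\phi=\pm\psi_h+u$, where $u$ is either $0$ or $\alpha_0+\alpha_h$. Then for $0\le t\le k\omega/\pi$,
\[
\log\ee e^{tF(\phi)}\le\frac{\pi t^2}{\omega}\log|h|+Ct.
\]
\end{thm}
\begin{proof}
The two signs are treated in the same way, so take the plus sign. Let $t>0$, and put
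\[
q=\pi t/\omega,\qquad m=1+q\sigma_h,\qquad D=D(\sigma_h).
\]
Since $\omega^2=2\pi g$, we have $t^2/8=gq^2/(4\pi)$. Define
\[
w:=\frac{q^2}{4\pi}|\nabla\phi|^2+qu.
\]
The function $\phi$ also satisfies \eqref{psider}. So $|\Delta w|$ is at most an absolute constant times $k^2\ell^{-4}$, which is at most $1$ if $C_0$ is large enough. Moreover, $|w|\le Cq$ and $|\nabla w|\le Cq\kappa^3$, with $\int\kappa^3\le C$. Corollary \ref{lincor} therefore gives
\[
H_m-E(m)\ge g\int w(\rho-m)-Cq\ge gF(w)-Cq.
\]
By \eqref{shift}, $H_1=H_m+gqF(\psi_h)-gq^2D/2$. By Theorem \ref{screenthm}, $E(m)\ge E(1)-Cq$. Combining these three facts,
\begin{equation}\label{response}
H_1-E(1)\ge gqF(\phi)+\frac{t^2}8F(|\nabla\phi|^2)-\frac g2q^2D-Cq.
\end{equation}

Let $f=e^{tF(\phi)/2}$. By Jensen's inequality,
\[
\frac{|\nabla f|^2}{2f^2}=\frac{t^2}8\sum_i|(\chi*\nabla\phi)(x_i)|^2\le\frac{t^2}8F(|\nabla\phi|^2)+\frac{t^2}8\int|\nabla\phi|^2.
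\]
Since $\int|\nabla\phi|^2=2\pi D+O(1)$, the last term is at most $gq^2D/2+Cq$. Now evaluate \eqref{response} in the state $f\Psi$ and use \eqref{gsr}. The terms containing $F(|\nabla\phi|^2)$ cancel, leaving
\[
gq\,\ee\bigl[F(\phi)e^{tF(\phi)}\bigr]\le(gq^2D+Cq)\,\ee e^{tF(\phi)}.
\]
By \eqref{psival}, this says that
\[
\frac d{dt}\log\ee e^{tF(\phi)}\le qD+C\le\frac{2\pi t}\omega\log|h|+C.
\]
Integrating from $0$ to $t$ proves the theorem.
\end{proof}

\subsection{Decay of the density matrices}
For $y,z\in\Lambda^k$ and $N\ge k$, the $k$-body density matrix of the ground state is
\[
\gamma_k(y;z):=\frac{N!}{(N-k)!}\int_{\Lambda^{N-k}}\Psi(y,X)\Psi(z,X)\,dX.
\]
By translation invariance, $\gamma_1(y;y+h)=\gamma(h)$. A gas without a condensate of single particles could still have a condensate of pairs or of larger clusters. This would appear as off-diagonal long-range order of some $\gamma_k$, in the sense of Yang \cite{yang}. The following theorem rules this out as well.

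\begin{thm}\label{mainthm}
Let $g>0$ and $\eta=r_s/4=\sqrt{g/(8\pi)}$. There is a constant $C$ depending only on $g$ such that for all $N$ and all $h\in\Lambda$,
\[
0\le\gamma(h)\le C(1+|h|)^{-\eta}.
\]
More generally, for each $k\ge1$ there is a constant $C$ depending only on $g$ and $k$ such that for all $N\ge k$ and all $h\in\Lambda$,
\[
\biggl(\int_{B(0,1)^k}\int_{B(h,1)^k}\gamma_k(y;z)^2\,dz\,dy\biggr)^{1/2}\le C(1+|h|)^{-k^2\eta}.
\]
\end{thm}
\begin{proof}
If $|h|<4\ell$, use $\gamma\le1$, the inequality $\gamma_k(y;z)^2\le\gamma_k(y;y)\gamma_k(z;z)$, and Lemma \ref{countlmm}. So suppose that $|h|\ge4\ell$. Let $F=F(\psi_h)$ and $t=k\omega/(2\pi)$. Then
\[
\pi t^2/\omega=k^2\eta,\qquad tk=2k^2\eta.
\]
For $y\in\Lambda^k$, define
\[
a_\pm(y):=\frac{N!}{(N-k)!}\int\Psi(y,X)^2e^{\pm tF(y,X)}\,dX.
\]
Since $\ell\ge4$, we have $F(\alpha_0+\alpha_h)\ge c\nu(0,1)+c\nu(h,1)-2$. So Theorem \ref{gaussthm} gives
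\begin{equation}\label{aplus}
\int_{B(0,1)^k}a_+\le\ee\bigl[\nu(0,1)^ke^{tF}\bigr]\le C\ee e^{tF(\psi_h+\alpha_0+\alpha_h)}\le C|h|^{k^2\eta}.
\end{equation}
The same bound holds for the integral of $a_-$ over $B(h,1)^k$.

Let $y\in B(0,1)^k$ and $z\in B(h,1)^k$. By \eqref{psival}, for every $X$,
\[
F(y,X)-F(z,X)=2k\log|h|+O(1).
\]
Therefore
\[
\Psi(y,X)\Psi(z,X)\le C|h|^{-tk}\,\bigl(\Psi e^{tF/2}\bigr)(y,X)\,\bigl(\Psi e^{-tF/2}\bigr)(z,X),
\]
and the Cauchy--Schwarz inequality gives
\begin{equation}\label{pointwise}
\gamma_k(y;z)\le C|h|^{-2k^2\eta}\sqrt{a_+(y)a_-(z)}.
\end{equation}
Squaring, integrating and using \eqref{aplus} proves the second claim. For the first, take $k=1$ and $z=y+h$ in \eqref{pointwise}, integrate over $y\in B(0,1)$, and use the Cauchy--Schwarz inequality and \eqref{aplus}.
\end{proof}

Magro and Ceperley \cite{mc} found that the momentum distribution diverges at long wavelengths only above a threshold density. For the exponent $r_s/4$, this threshold is $r_s=8$. Theorem \ref{mainthm} shows that there is no divergence for $r_s>8$, and limits the divergence for smaller $r_s$.

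\begin{cor}
In the ground state, the expected number of particles in any normalized one-particle state is at most
\[
\begin{cases}
CN^{1-r_s/8}&\text{if }r_s<8,\\
C\log(N+1)&\text{if }r_s=8,\\
C&\text{if }r_s>8,
\end{cases}
\]
where $C$ depends only on $g$. In particular, there is no Bose--Einstein condensate at any density.
\end{cor}
\begin{proof}
The operator $\gamma_1$ is convolution with the nonnegative function $\gamma$, so its norm is $\int_\Lambda\gamma$. Integrate the bound of Theorem \ref{mainthm}, recalling that $L=\sqrt N$.
\end{proof}

\subsection{States of nearly minimal energy}
In problems of symmetry breaking, one also wants to know whether order can be induced by a perturbation that is small compared with the volume. The next theorem shows that a condensate cannot be produced in this way. For a normalized symmetric function $\Phi$ on $\Lambda^N$, possibly complex, let
\[
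n_0(\Phi):=\frac1N\int_{\Lambda^{N-1}}\biggl|\int_\Lambda\Phi(y,X)\,dy\biggr|^2dX.
\]
This is the fraction of particles with momentum zero.

\begin{thm}\label{approxthm}
Let $1/N\le\delta\le1/2$, and let $\Phi\in H^1(\Lambda^N)$ be normalized and symmetric, with $(\Phi,H\Phi)\le E_0+\delta N$. Then
\[
n_0(\Phi)\le C\bigl(\log(1/\delta)\bigr)^{-1/8},
\]
where $C$ depends only on $g$.
\end{thm}
\begin{proof}
Take $k=1$. We may assume that $\delta$ is small. Let $R=\delta^{-1/2}/10\le L/10$, and define
\[
\gamma_\Phi(h):=\iint\overline{\Phi(y,X)}\,\Phi(y+h,X)\,dy\,dX.
\]
We will show that
\begin{equation}\label{approxclaim}
|\gamma_\Phi(h)|\le C(\log|h|)^{-1/8}\qquad\text{for }\sqrt R\le|h|\le R.
\end{equation}
This implies the theorem. Indeed, the Fourier coefficients of $\gamma_\Phi$ are nonnegative and sum to one, and the constant term is $n_0(\Phi)$. So if $\mu$ is the uniform probability measure on $B(0,R/2)$, then
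\[
n_0(\Phi)\le\iint\gamma_\Phi(y-z)\,d\mu(y)\,d\mu(z)\le\frac CR+C(\log R)^{-1/8}.
\]

Fix $h$ as in \eqref{approxclaim}, and put $\lambda=\sqrt{\log|h|}\ge1$. We first construct a compactly supported field for $\sigma_h$. In the plane, the field $-(2\pi)^{-1}\nabla\log|\cdot|*\sigma_h$ has divergence $-\sigma_h$. Outside $B(0,3|h|/2)$ it is the rotated gradient of a single-valued function, namely a constant multiple of $\arg y-\arg(y-h)$. On the annulus $2|h|\le|y|\le3|h|$, the derivatives of this function of order $r\ge0$ are bounded by $C_r|h|^{-r}$. Cut this function off smoothly across the annulus. The result is a field $\xi_h$, supported in $B(0,3|h|)$, that has divergence $-\sigma_h$ and satisfies the bounds of Definition \ref{dipdef} with an absolute constant. In particular, $\int|\xi_h|^2\le C\lambda^2$.

Choose points $y_1,\ldots,y_J$ at mutual distance at least $10|h|$, with $J\ge cN/|h|^2$. Note that $\delta N\le CJ$. Let $F_j=F(\psi_h(\cdot-y_j))$. For each $\ep\in\{-1,1\}^J$, the function
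\[
\sigma=\sum_j\ep_j\sigma_h(\cdot-y_j)
\]
is a system of $J$ dipoles, with the field $\sum_j\ep_j\xi_h(\cdot-y_j)$. The summands of this field have disjoint supports, so $D(\sigma)\le CJ\lambda^2$ by \eqref{thomson}. Theorem \ref{screenthm} with $q=1/\lambda$, together with \eqref{shift}, gives
\begin{equation}\label{signs}
H-E_0\ge\frac g\lambda\sum_j\ep_jF_j-CJ.
\end{equation}

Next we let the signs depend on the configuration. Choose smooth real functions $\zeta_+$ and $\zeta_-$ on $\rr$ with $\zeta_+^2+\zeta_-^2=1$, such that $\zeta_\pm(s)=0$ when $\pm s\le-1$. Let $f_\ep=\prod_j\zeta_{\ep_j}(F_j/\lambda)$. Then $\sum_\ep f_\ep^2=1$, and
\[
\sum_\ep f_\ep^2\,\ep_j\frac{F_j}\lambda\ge\frac{|F_j|}\lambda-2,\qquad\sum_\ep|\nabla f_\ep|^2\le\frac C{\lambda^2}\sum_j|\nabla F_j|^2.
\]
In the second inequality the cross terms vanish, because $\zeta_+\zeta_+'+\zeta_-\zeta_-'=0$. The product rule gives the IMS localization formula
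\[
\sum_\ep(f_\ep\Phi,Hf_\ep\Phi)=(\Phi,H\Phi)+\frac12\int|\Phi|^2\sum_\ep|\nabla f_\ep|^2.
\]
Applying \eqref{signs} to each $f_\ep\Phi$, we obtain
\begin{equation}\label{ims}
\frac g\lambda\sum_j\int|\Phi|^2|F_j|\le CJ+\frac C{\lambda^2}\sum_j\int|\Phi|^2|\nabla F_j|^2.
\end{equation}

The same inequality holds for each translate $\Phi_a(x)=\Phi(x_1+a,\ldots,x_N+a)$. Let $\pp'$ be the average of the measures $|\Phi_a|^2dx$ over $a\in\Lambda$, with expectation $\ee'$. It is translation invariant and has density one. So each $F_j$ has the law of $F=F(\psi_h)$, and
\[
\ee'|\nabla F|^2=\int|\chi*\nabla\psi_h|^2\le C\lambda^2.
\]
Averaging \eqref{ims} gives $\ee'|F|\le C\lambda$. Hence the event $\mathcal A=\{|F|\ge\lambda^2/2\}$ satisfies $\pp'(\mathcal A)\le C/\lambda$. Moreover, all terms of $H_1$ are nonnegative, so \eqref{extensive} gives $\ee'\sum_{i<j}K(x_i-x_j)\le CN$. Since $K\ge c$ on the unit disc, translation invariance then implies $\ee'\nu(z,1)^2\le C$ for all $z$.

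Finally, $\pi\gamma_\Phi(h)$ is the average over $a$ of
\[
N\int_{B(0,1)}\int\overline{\Phi_a(y,X)}\,\Phi_a(y+h,X)\,dX\,dy.
\]
In this integral $F(y,X)-F(y+h,X)\ge\lambda^2$, by \eqref{psival}. So at least one of the two configurations belongs to $\mathcal A$. Two applications of the Cauchy--Schwarz inequality give
\[
|\gamma_\Phi(h)|\le C\bigl(\ee'[(\nu(0,1)+\nu(h,1))1_{\mathcal A}]\bigr)^{1/2}\le C\pp'(\mathcal A)^{1/4}\le C\lambda^{-1/4}.
\]
This is \eqref{approxclaim}.
\end{proof}

\section{Open problems}
The following questions are not answered by this paper.
\begin{enumerate}
\item Prove that $\gamma(h)\ge c(1+|h|)^{-r_s/4}$ for small $r_s$. With Theorem \ref{mainthm}, this would give the full prediction of Magro and Ceperley at high density.
\item Show that $\gamma$ decays faster than any power when $r_s$ is large.
\item Replace the logarithm in Theorem \ref{approxthm} by a power of $\delta$. Evaluating $|h|^{-\eta}$ at $|h|=\delta^{-1/2}$ suggests the power $\delta^{r_s/8}$.
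\item Prove an upper bound at inverse temperature $\beta<\infty$ with exponent $\eta\coth(\beta\omega/2)$, which is the value in \cite{mdt} when the superfluid fraction is one.
\item Extend the results to other boundary conditions, and to particles with an additional short-range interaction or a hard core.
\end{enumerate}

\end{document}
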